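\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Lb}{\underline L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}

\title[Collapse and expansion of bubbles]{On the collapse and expansion of Kaluza--Klein bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the five-dimensional vacuum Einstein equations for spherically symmetric Kaluza--Klein bubbles, with data free of trapped and antitrapped orbits. Let $R$ and $r$ be the radii of the circle and of the sphere. We prove that, below the mass of the static bubble, the fate of the solution is decided by the initial maximum of $R/r$. If this maximum is less than $4/(3\sqrt3)$, the solution is global and its expansion is unbounded. If it is larger, the bubble ends at a finite advanced time and the spacetime is null geodesically incomplete. In that case a closed trapped surface forms, possibly after an arbitrarily small $C^{1,\alpha}$ perturbation of the data. Equality does not occur, and no smallness is assumed. The criterion classifies the whole vacuum Brill--Horowitz family. In particular, the static bubble is nonlinearly unstable and is the exact threshold between global and singular evolution in this family, a picture previously supported by numerical simulations and linear analysis.
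\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model, the static bubble, and the Brill--Horowitz data}
A \emph{Kaluza--Klein bubble} is a vacuum spacetime with Cauchy surface $\Sigma=\mathbb R^2\times S^2$ which looks like $\mathbb R^{1+3}\times S^1$ at infinity. We assume $O(2)\times SO(3)$ symmetry, so that
\begin{equation}\label{metric}
 g=-R^{-1}\Omega^2\,du\,dv+r^2d\sigma_{S^2}^2+R^2dz^2,\qquad z\in\mathbb R/2\pi\mathbb Z,
\end{equation}
where $\Omega,r,R$ depend on $(u,v)$. The bubble itself is the timelike set $\Gamma=\{R=0\}$, where the circle closes off smoothly and $r>0$. The unit of length is fixed by $R\to1$ at spatial infinity.

Brill and Horowitz \cite{BH} found the time-symmetric vacuum data
\begin{equation}\label{BHdata}
 \frac{dr^2}{U}+r^2d\sigma_{S^2}^2+U\,dz^2,\qquad
 U=\Bigl(1-\frac{r_+}r\Bigr)\Bigl(1-\frac{r_+-2r_+^2}{r}\Bigr),\qquad r\ge r_+,
\end{equation}
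where $r_+>0$ is the radius of the bubble. Their mass is
\begin{equation}\label{BHmass}
 M=\tfrac18-\tfrac12\bigl(r_+-\tfrac12\bigr)^2 .
\end{equation}
The value $r_+=1$ gives Witten's expanding bubble of nothing \cite{Witten}. The value $r_+=1/2$ gives the \emph{static bubble}, the product of the time axis with the Euclidean Schwarzschild metric. It is geodesically complete and has mass $1/8$.

\subsection{Context and main results}
The static bubble has a growing mode, which comes from the negative mode of Gross, Perry, and Yaffe \cite{GPY}; see Sarbach and Lehner \cite{SL2}. It has been interpreted as the top of the energy barrier between small and large bubbles \cite{Brown}, and the outcome of its instability is discussed in \cite{EHO}. Corley and Jacobson \cite{CJ} computed the initial acceleration of \eqref{BHdata}: the bubble starts to grow if $r_+>1/2$ and to shrink if $r_+<1/2$. They left open whether a growing bubble can later collapse and whether a shrinking one can bounce. The evolution was simulated in \cite{SS,SL1}, with conflicting conclusions about singularities. Sarbach and Lehner \cite{SL1} observed continued expansion in the first case and collapse to a black string in the second. Collapse of the perturbed static bubble is also seen in the recent simulations \cite{Micro}.

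The rigorous nonlinear theory concerns the stability of the flat Kaluza--Klein spacetime \cite{HSW} and semilinear waves on Witten's bubble \cite{Gautam}. We know of no earlier theorem on the nonlinear fate of data near the static bubble. The results below cover all masses $M<1/8$. Put
\[
 x:=\frac Rr,\qquad x_c:=\frac4{3\sqrt3}.
\]
The number $x_c$ is the maximum of $x$ on the static bubble.

\subsubsection*{Expansion}
If $\max_\Sigma x<x_c$, Theorem~\ref{thm-expand} shows that the solution is global and has no trapped orbit. Moreover $r$ is unbounded on the orbits of any fixed volume.

\subsubsection*{Collapse}
If $\max_\Sigma x>x_c$, Theorem~\ref{thm-collapse} shows that every solution is singular at a finite advanced time. Trapped surfaces form for a dense set of such data. Theorem~\ref{thm-BH} applies both results to \eqref{BHdata}, where the transition takes place exactly at $r_+=1/2$.

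\subsubsection*{Key analytical ingredients}
The dichotomy is a gravitational counterpart of the potential-well theorems of Payne and Sattinger \cite{PS} and of Kenig and Merle \cite{KM}. The first ingredient is that the two wells are described here by pointwise inequalities. The static bubble traces a curve with a cusp in a plane of two scale-invariant quantities, and any other slice can cross its branches in one direction only. The branches correspond to York's two Schwarzschild fillings of $S^1\times S^2$ \cite{York}, and the comparison is in the spirit of Shi and Tam \cite{ST}.

The second ingredient is that a solution which stops radiating becomes static, a principle familiar from the work of Duyckaerts, Kenig, and Merle \cite{DKM}. For collapsing data we apply it at the scale of the outermost strong-field sphere, together with an estimate that prevents a solution from hovering just outside a horizon. This excludes collapse in infinite time, the analogue of the blow-up at infinity in the dichotomy of Luk and Oh \cite{LO}.

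Third, a maximum principle for Christodoulou's radiative variable \cite{Ch86} shows that the bubble cannot end in a region of negative Hawking mass. This forces a power-law blue-shift near an untrapped singularity.

Finally, the blue-shift turns a small pulse into a trapped surface. This mechanism is due to Christodoulou \cite{Ch99}. See Liu and Li \cite{LL} for a proof by a priori estimates, and \cite{Li} and its references for H\"older perturbations. We prove the version that is needed here.

\subsection{Organization of the paper}
Section~2 records the reduced equations and their static solutions, and Section~3 constructs the two wells. The theorems are stated in Section~4. Section~5 develops the continuation and rigidity lemmas, which are combined in Section~6. The regularity of the bubble, Lemma~\ref{lem-end}, is proved in Section~7.

\subsection{Notation}
We set
\[
 \psi=\log R,\quad A=r^2R,\quad \rho=\sqrt A,\quad
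 \lambda=\partial_v\rho,\quad \nu=\partial_u\rho,\quad
 \theta=\rho\,\partial_v\psi,\quad \zeta=\rho\,\partial_u\psi.
\]
The volume of an orbit $S^2\times S^1$ is proportional to $A$. The Hawking mass $m$ is defined by
\[
 N:=-\frac{4\lambda\nu}{\Omega^2}=1-\frac{2m}\rho .
\]
Where $\lambda>0>\nu$ we also use
\begin{gather*}
 L=\frac\rho\lambda\,\partial_v,\qquad \Lb=\frac\rho\nu\,\partial_u,\qquad
 p=L\psi,\qquad q=\Lb\psi,\qquad h=p+\psi,\qquad a=Lh,\\
 b=\frac1N-1,\qquad \kappa=\frac\lambda N,\qquad Y=2x\sqrt N .
\end{gather*}
Thus $L$ and $\Lb$ are $\rho\,d/d\rho$ along outgoing and ingoing rays. Note that $x=e^{3\psi/2}/\rho$ and $Y=|\nabla A|_g/r^2$. Smoothness of $g$ gives $x=0$ and $Y=1$ on $\Gamma$, and hence $m\to-\infty$ at $\Gamma$.

\section{Reduced Equations and Static Solutions}

\subsection{The equations}
Away from $\Gamma$, the vacuum equations for \eqref{metric} are the Einstein--scalar field equations $\operatorname{Ric}=\frac32\,d\psi\otimes d\psi$ for the metric $g_4=-\Omega^2du\,dv+\rho^2d\sigma^2_{S^2}$. They read
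\begin{gather}
 \partial_u\partial_vA=-\frac{\Omega^2}2,\qquad
 \partial_u\partial_v\log\Omega^2=\frac{\Omega^2+4\lambda\nu-3\theta\zeta}{2\rho^2},\label{wave}\\
 \partial_v\frac{\lambda}{\Omega^2}=-\frac{3\theta^2}{4\rho\Omega^2},\qquad
 \partial_u\frac{\nu}{\Omega^2}=-\frac{3\zeta^2}{4\rho\Omega^2},\label{ray}\\
 \partial_u\theta=-\frac{\lambda\zeta}\rho,\qquad \partial_v\zeta=-\frac{\nu\theta}\rho.\label{scalar}
\end{gather}
Where $\lambda>0>\nu$ they imply
\begin{equation}\label{kappa}
 \partial_u\log\kappa=-\frac{3\zeta^2}{4\rho|\nu|},\qquad
 \partial_v\log|\nu|=\frac{(1-N)\kappa}\rho,\qquad
 \partial_v(\rho N)=\lambda-\frac{3\theta^2}{4\kappa},
\end{equation}
and, in scale-invariant form,
\begin{gather}
 L\log N=b-\tfrac34p^2,\quad Lm=\tfrac38\rho Np^2,\quad L\log|\nu|=b,\quad \Lb p=-bp-q,\label{inv}\\
 L\log x=\tfrac32p-1,\qquad L\log Y^2=\frac1N-\tfrac34(p-2)^2.\label{xY}
\end{gather}
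These identities remain true when $(L,p,\lambda)$ and $(\Lb,q,\nu)$ are exchanged. Since $[\Lb,L]=(1-b)(L-\Lb)$, we also have
\begin{equation}\label{ha}
 \Lb h=-bp,\qquad L(\rho p)=\rho a,\qquad
 \Lb a=(1-2b)a+3bp-\tfrac34(1+b)p^3 .
\end{equation}
All these equations are invariant under multiplying $\rho$, $m$, and $\Omega$ by a constant while keeping $\psi$. When we rescale in this way, $x$ and $Y$ are still evaluated in the original units.

\subsection{Data and developments}
Smooth symmetric vacuum data on $\Sigma$ have a unique maximal future development \cite{CBG}, which inherits the symmetry. As usual (compare \cite{Daf}), we identify its orbit space with a relatively open past subset $\cQ$ of
\[
 \cW=\{(u,v):u+v\ge0,\ v\ge u\},\qquad \Sigma=\{u+v=0\},\qquad \Gamma=\cQ\cap\{u=v\}.
\]

\begin{definition}
The data are \emph{admissible} if $\lambda>0>\nu$ on $\Sigma\setminus\Gamma$ and if, at the infinite end of $\Sigma$,
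\[
 \rho\to\infty,\qquad m\to M\in\mathbb R,\qquad |\nu|\le C\lambda,\qquad
 \psi=O(\rho^{-1}),\qquad h,\,a=O(\rho^{-2}).
\]
\end{definition}

All data below are admissible. The bound $|\nu|\le C\lambda$ allows us to choose the coordinate $v\in[0,\infty)$ on $\Sigma$ so that $\lambda=1$ for large $v$. We write
\[
 v_*:=\sup_\Gamma v .
\]
Then $\cQ=\cW$ if and only if $v_*=\infty$.

By \eqref{ray}, $\nu<0$ on $\cQ\setminus\Gamma$. An orbit is \emph{trapped} if also $\lambda<0$ there. By \eqref{wave} and \eqref{ray}, the set
\[
 \cR:=\{\partial_vA>0\}\subset\cQ
\]
is an open past set. It contains $\Sigma$ and $\Gamma$, so $\cR=\cQ$ if $v_*=\infty$. Since $\partial_u\partial_vA<0$, a trapped orbit exists if and only if $\cR\ne\cQ$. In $\cR$ the mass is nondecreasing in $v$ and nonincreasing in $u$, and $m\le M$.

The data are determined by $\rho,\lambda,\nu,\psi,\theta,\zeta,N$ on $\Sigma$. Indeed, \eqref{ray} determines both derivatives of $\Omega$, and the remaining constraint is
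\begin{equation}\label{constraint}
 \frac{d(\rho N)}{d\rho}=1-\frac34N\,\frac{\lambda p^2+|\nu|q^2}{\lambda+|\nu|}.
\end{equation}
For $f\in C_c^\infty((0,\infty))$, the \emph{data perturbed by $f$} are defined as follows. We keep $\rho,\lambda,\nu,\psi$, add $f(v)$ to both $\theta$ and $\zeta$, and solve \eqref{constraint} with $N$ unchanged near $\Gamma$. The equation is linear and keeps $N$ positive, and the new data are admissible. They have the same function $x$. If $f\to0$ in $C^\alpha$ with support in a fixed compact set, the mass converges, and the two fundamental forms converge in $C^{1,\alpha}\times C^\alpha$.

\subsection{Static solutions}\label{sec-static}
A static solution is a solution of \eqref{inv} that depends on $\rho$ alone, so that $q=p$. Given $\bar M,F\in\mathbb R$, we use the following one on an interval $(\rho_-,\infty)$. It satisfies \eqref{ha} and
\[
 \bar m=\bar M+O(\rho^{-1}),\qquad \rho\bar p=F+O(\rho^{-1}),\qquad \bar a=O(\rho^{-2}),\qquad\bar\psi(\infty)=0 .
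\]

If $F=0$, it is the Schwarzschild solution $\bar\psi=0$, $\bar N=1-2\bar M/\rho$, with $\rho_-=\max(2\bar M,0)$.

If $F\neq0$, it is the solution of \cite{JNW}, given by
\begin{equation}\label{JNW}
 \frac1{\bar N}=1+c\bar p-\tfrac34\bar p^2,\qquad
 \rho\frac{d\bar p}{d\rho}=-\frac{\bar p}{\bar N},\qquad c=\frac{2\bar M}F .
\end{equation}
Here $\rho_-=0$. As $\rho\to0$, $\bar p$ tends to the root $p_0$ of the quadratic that has the sign of $F$, and $\bar N\to\infty$. The static bubble is the case $p_0=2$, $c=1$, $\bar M=1/8$.

\section{A pointwise potential well below the static mass}
In the $(x,Y)$-plane the static bubble traces the curve
\[
 x=2s(1-s^2),\qquad Y=(1-s^2)(1+3s^2),\qquad 0\le s\le1 .
\]
It runs from $(0,1)$ to a cusp at $(x_c,4/3)$, where $s=1/\sqrt3$, and then to $(0,0)$. Write the first branch as $Y=Y_+(x)$ and the second as $Y=Y_-(x)$. Both functions are $C^1$ on $[0,x_c]$, with slope $2s$ at the point of parameter $s$. Moreover
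\begin{equation}\label{branches}
 Y_+\le\tfrac43,\qquad Y_-\ge\sqrt3\,x,\qquad Y_-(x)=2x\bigl(1-\tfrac x8+O(x^2)\bigr).
\end{equation}

For $P\in\cR$ let $\gamma_P$ be the future boundary of $J^-(P)\cup\Sigma$. This curve starts on $\Gamma$, possibly runs along $\Sigma$, and follows an outgoing ray to $P$. It then follows the ingoing ray from $P$ back to $\Sigma$ and continues along $\Sigma$ to infinity. On $\gamma_P$ the function $\rho$ increases from $0$ to $\infty$, and $\rho\,d/d\rho$ is a convex combination of $L$ and $\Lb$. In particular $m$ is nondecreasing.

\begin{lemma}[Comparison with the static bubble]\label{lem-compare}
Wherever $x\le x_c$ on $\gamma_P$,
\[
 \rho\frac d{d\rho}\bigl(Y-Y_\pm(x)\bigr)\le-\frac{4sx}Y\bigl(Y-Y_\pm(x)\bigr),
 \qquad 2s=Y_\pm'(x)\ge0 .
\]
\end{lemma}
\begin{proof}
Put $w=p-2$. By \eqref{xY}, $LY=2x^2/Y-\frac38Yw^2$ and $Lx=x(2+\frac32w)$. Completing the square gives
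\[
 LY-2s\,Lx=\frac{2x}Y\bigl((1+3s^2)x-2sY\bigr)-\frac38Y\Bigl(w+\frac{4sx}Y\Bigr)^2 .
\]
On either branch $(1+3s^2)x=2sY_\pm(x)$. This proves the inequality for $L$, and the computation for $\Lb$ is the same.
\end{proof}

\begin{proposition}[The two wells]\label{prop-well}
Assume $M<1/8$. Then $\max_\Sigma x\ne x_c$, and the following hold.
\begin{enumerate}[(i)]
\item At every point of $\cR$ with $m\le0$, one has $x\le2/3$ and $Y\le Y_+(x)$.
\item If $\max_\Sigma x<x_c$, then $\cR=\cQ$, $x<x_c$, and $N>3/4$. The function $Y-Y_-(x)$ is positive and nonincreasing along every $\gamma_P$.
\item If $\max_\Sigma x>x_c$, then every $\gamma_P$ contains a point where $x=x_c$ and $m\ge\rho/8$. At this point $\rho\le8M<1$.
\end{enumerate}
\end{proposition}
\begin{proof}
The function $Y-Y_+(x)$ vanishes on $\Gamma$. By Lemma~\ref{lem-compare},
\begin{equation}\label{upper}
 Y\le Y_+(x)\le\tfrac43\qquad\text{on $\gamma_P$, up to the first point where $x=x_c$.}
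\end{equation}
If $m(P)\le0$, then $N\ge1$, that is $2x\le Y$, on the part of $\gamma_P$ before $P$. Since $2/3<x_c$, \eqref{upper} proves (i).

Near the infinite end of $\Sigma$, \eqref{branches} gives
\[
 Y-Y_-(x)=2\bigl(\tfrac18-M+o(1)\bigr)\rho^{-2}>0 .
\]
Suppose that $x\le x_c$ on all of $\gamma_P$. Lemma~\ref{lem-compare} then shows that $Y-Y_-(x)$ is positive and nonincreasing on $\gamma_P$. As $Y_-(x_c)=4/3$, it follows from \eqref{upper} that the value $x_c$ is not attained. Hence $\max_{\gamma_P}x\ne x_c$ for every $P\in\cR$. This maximum is continuous in $P$, and $\cR$ is connected. It therefore stays on the same side of $x_c$ as $\max_\Sigma x$.

In case (ii), $Y>Y_-(x)\ge\sqrt3\,x$ gives $N>3/4$ in $\cR$. Thus $\cR$ is closed in $\cQ$, and so it equals $\cQ$. In case (iii), at the first point with $x=x_c$ we have $N\le(4/3)^2/(4x_c^2)=3/4$. This is the inequality $m\ge\rho/8$.
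\end{proof}

\section{Main results}
The first two theorems exhaust the admissible data of mass less than $1/8$.

\begin{theorem}[Expansion]\label{thm-expand}
Assume $M<1/8$ and $\max_\Sigma x<x_c$.
\begin{enumerate}[(i)]
\item The solution is global, that is, $\cQ=\cW$. There is no trapped orbit, and every radial null geodesic is future complete.
\item For every $\rho_0>0$,
\[
 \sup_{\{\rho=\rho_0\}}r=\infty,\qquad \inf_{\{\rho=\rho_0\}}R=0,\qquad \inf_{\{\rho=\rho_0\}}m=-\infty .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Collapse]\label{thm-collapse}
Assume $M<1/8$ and $\max_\Sigma x>x_c$.
\begin{enumerate}[(i)]
\item One has $v_*<\infty$, and the development is future null geodesically incomplete.
\item Either the development contains a trapped orbit, or there are smooth functions $f_j$, with supports shrinking to $v_*$ and
\[
 \|f_j\|_{C^{1/20}}+\|f_j'\|_{L^1}\to0,
\]
such that the data perturbed by $f_j$ develop a trapped orbit.
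\end{enumerate}
\end{theorem}

\begin{theorem}[The static bubble is the threshold]\label{thm-BH}
The data \eqref{BHdata} satisfy the hypotheses of Theorem~\ref{thm-expand} for every $r_+>1/2$, and those of Theorem~\ref{thm-collapse} for every $0<r_+<1/2$. Consequently the static data are a smooth limit of globally expanding data, and also of data with incomplete development. They are a $C^{1,1/20}\times C^{1/20}$ limit of admissible data that develop closed trapped surfaces.
\end{theorem}

\begin{remark}
The static bubble is global and does not expand, so the dichotomy cannot be extended to $M=1/8$.
\end{remark}

\begin{remark}
The formation of a trapped orbit is stable under smooth perturbations of the data, by Cauchy stability. Since $\rho$ is bounded in its future, such an orbit lies in a black hole region. We obtain it for a dense set of collapsing data, in a topology of finite regularity as in \cite{Ch99}, whereas incompleteness holds for all of them. We do not prove convergence to a black string, or a rate of expansion in Theorem~\ref{thm-expand}.
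\end{remark}

\section{Technical Preliminaries}
From now on $M<1/8$. We begin with the standard extension principle away from the bubble.

\begin{lemma}\label{lem-ext}
Let $P\in\cW\setminus\Sigma$ satisfy $v>u$. If $J^-(P)\setminus\{P\}\subset\cR$ and $\rho$ has a positive lower bound on this set near $P$, then $P\in\cQ$.
\end{lemma}
\begin{proof}
Work in a small characteristic rectangle with future corner $P$. Monotonicity bounds $\rho$, $|m|$, and $\kappa$ from above. Hence $\lambda=N\kappa$ is bounded, and so is $\log|\nu|$ by \eqref{kappa}. The linear system \eqref{scalar} now bounds $\theta$ and $\zeta$. Then \eqref{kappa} bounds $\log\kappa$, and therefore $\log\Omega^2$. Higher derivatives satisfy linear equations and are bounded by induction. Local existence and maximality give $P\in\cQ$.
\end{proof}

The next lemma describes the end of the bubble. Its proof is given in Section~7.

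\begin{lemma}[Positive mass at a first singularity]\label{lem-end}
Suppose that $\cR=\cQ$ and $v_*<\infty$. Then the ray $\{v=v_*,\ -v_*\le u<v_*\}$ lies in $\cQ$. Along it $\rho\to0$ and $m>0$.
\end{lemma}

\begin{corollary}[Power-law blue-shift]\label{cor-blue}
In this situation, each ingoing ray with $v<v_*$ close to $v_*$ contains a point $P_v$ with $m(P_v)=0$, and $\rho(P_v)\to0$ as $v\uparrow v_*$. Integrating along the ray between $P_v$ and $\Sigma$, we have
\begin{equation}\label{blue}
 \int b\,\frac{d\rho}\rho\ge\frac13\log\frac1{\rho(P_v)}-C .
\end{equation}
\end{corollary}
\begin{proof}
The first assertions follow from Lemma~\ref{lem-end} by continuity, since $m\to-\infty$ at $\Gamma$. By \eqref{inv} and \eqref{xY},
\[
 \Lb\log(Nx^{2/3})=b-\tfrac13-\tfrac34\bigl(q-\tfrac23\bigr)^2\le b-\tfrac13 .
\]
Proposition~\ref{prop-well}(i) gives $Nx^{2/3}\le1$ at $P_v$. On $\Sigma$ this quantity is bounded below near $v_*$. Integration proves \eqref{blue}.
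\end{proof}

We turn to global solutions. Let $B\in\cQ\setminus\Gamma$, and let $s$ be a $g_4$-affine parameter, starting at $0$, on a ray leaving $B$ in a direction of decreasing $\rho$. By \eqref{ray}, $|d\rho/ds|$ is nondecreasing. We call the ray \emph{long} if $s\,|d\rho/ds|\ge\rho(B)/2$ at one of its points. A ray that reaches the radius $\rho(B)/2$ is long. The following lemma is a smooth version of the relation between the masses around two crossing null shells \cite{DtH}.

\begin{lemma}[No hovering]\label{lem-hover}
There is a universal constant $N_0>0$ with the following property. If $\cQ=\cW$, the past outgoing ray from $B$ is long, and $N(B)\le N_0$, then $x(B)\le1$.
\end{lemma}
\begin{proof}
Rescale so that $\rho(B)=1$. Fix a small universal $\eta>0$ and put $N_0=\eta^2/16$. The future ingoing ray from $B$ reaches $\Gamma$, so it is long as well. Stop each of the two rays where $s\,|d\rho/ds|=\eta$. Choose null coordinates in which they become the edges $[0,1]\times\{0\}$ and $\{0\}\times[-1,0]$ of the square $S=[0,1]\times[-1,0]$, affinely parametrized. Then $\Omega^2$ equals a constant $d^2$ on both edges. On the first edge $|\nu|\le\eta$, and on the second $\lambda\le\eta$, with equality at the far ends. By \eqref{ray},
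\[
 \int_0^1\zeta^2(u,0)\,du+\int_{-1}^0\theta^2(0,v)\,dv\le C\eta .
\]
Equation \eqref{wave} says that $\partial_u(\rho\lambda)=\partial_v(\rho\nu)=-\Omega^2/4$. Since $\lambda>0>\nu$ on the edges, we get $d^2\le4\lambda(B)$ and $d^2\le4|\nu(B)|$. Multiplying these gives
\[
 d^2\le4N(B)\le\eta^2/4 .
\]

Assume that $\Omega^2\le2d^2$ and $\rho\ge1/2$ on a subrectangle of $S$ with corner $B$. Then $\rho\lambda$ and $\rho\nu$ differ from their edge values by at most $d^2/2$. Hence $\lambda$, $|\nu|$, and $1-\rho$ are $O(\eta)$. The coefficients in \eqref{scalar} are thus $O(\eta)$, and
\[
 |\zeta(u,v)-\zeta(u,0)|+|\theta(u,v)-\theta(0,v)|\le C\eta^{3/2}.
\]
It follows that $|\psi-\psi(B)|\le C\sqrt\eta$ and $\iint|\theta\zeta|\le C\eta$. Now \eqref{wave} yields $|\log(\Omega^2/d^2)|\le C\eta$. This improves the assumptions. By continuity, $S$ does not meet $\Gamma$ and the estimates hold on all of $S$.

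At the corner $B'=(1,-1)$ we have $\lambda,|\nu|\ge\eta/2$, and so $N(B')\ge\eta^2/(2d^2)>1$. Proposition~\ref{prop-well}(i) gives $x(B')\le2/3$. Therefore $x(B)\le\frac23e^{C\sqrt\eta}\le1$.
\end{proof}

\begin{lemma}[Static limits]\label{lem-limit}
Let $\cQ=\cW$. Consider a sequence of rescalings of the solution, each with its own parametrization of $u$, and use $(u,\rho)$ as coordinates. Suppose there are $C_0$ and $\rho_0$ such that, for every $T$ and all large $j$, the $j$th solution is defined on $[-T,0]\times[\rho_0,T]$ and satisfies
\begin{equation}\label{quiet-hyp}
 |m|+\rho|p|+\rho^2|a|\le C_0,\qquad C_0^{-1}\le|\nu|\le C_0
\end{equation}
there. Let $T_j\to\infty$. Then there are a subsequence, numbers $u_j\in[-T_j,0]$, and a static solution with $\bar M\ge\liminf_j m(0,\rho_0)$ such that, for all $\rho_-<s<s'$,
\[
 (p,N)-(\bar p,\bar N)\to0\qquad\text{uniformly on }[u_j-1,u_j]\times[s,s'].
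\]
On these sets $|\nu|$ has a positive lower bound independent of $j$.
\end{lemma}
\begin{proof}
\emph{Choice of a window.} Given a large integer $k$, choose $j=j(k)$ so large that $T_j\ge k^3$ and \eqref{quiet-hyp} holds with $T=k^4$. Consider the ingoing ray through $(0,k^2)$ for $-k^3\le u\le0$. The mass is monotone along it, so there is a $u$-interval of length $k$ on which $m$ varies by at most $2C_0k^{-2}$. On this part of the ray $\int q^2d\rho\le Ck^{-2}$, $|p|\le C_0k^{-2}$, and $d(\rho p)/d\rho=(1-b)p-q$. Thus $\rho p$ varies by $O(k^{-1/2})$.

Let $u_j$ be the midpoint of the interval, and translate it to $0$. Along a subsequence, $m\to\bar M$ and $\rho p\to F$ on these segments. The lower bound for $\bar M$ follows from the monotonicity of $m$. Along outgoing rays the $\rho$-derivatives of $m$ and $\rho p$ are $O(\rho^{-2})$. Hence
\[
 |m-\bar M|+|\rho p-F|\le C/\rho+o(1)\qquad\text{for }|u|\le k/2,\quad \rho_0\le\rho\le k^2 .
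\]

\emph{Large radii.} Take the static solution with parameters $(\bar M,F)$, and set
\[
 E(s)=\sup_{T}\,\limsup_{j}\sup_{|u|\le T,\ \rho=s}\bigl(|m-\bar m|+\rho|p-\bar p|\bigr).
\]
Define $E_1(s)$ in the same way from $|a-\bar a|$. Then $E\le C/s$ and $E_1\le C/s^2$. Subtract the static equations from those for $m$ and $\rho p$ along future outgoing rays, and from the one for $a/\rho$ along past ingoing rays. Integrate from $s$ to $s'$; on the ingoing rays $u$ changes by at most $C_0s'$. Fatou's lemma and the limit $s'\to\infty$ give, for large $s$,
\[
 E(s)\le\int_s^\infty\Bigl(E_1+\frac{CE}{\rho^2}\Bigr)d\rho,\qquad
 E_1(s)\le Cs\int_s^\infty\Bigl(\frac{E_1}{\rho^3}+\frac E{\rho^4}\Bigr)d\rho .
\]
The finite number $K=\sup_{s\ge\rho_2}(E+s^{3/2}E_1)$ therefore satisfies $K\le C\rho_2^{-1/2}K$. It vanishes if $\rho_2$ is large.

\emph{Smaller radii.} Fix $s\in(\rho_-,\rho_2)$ and $T$. Let $v=v_T$ be the ingoing ray through $(-T,\rho_2)$, and put
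\[
 \Delta=\{u\le0,\ v\ge v_T,\ s\le\rho\le\rho_2\}.
\]
The future outgoing ray and the past ingoing ray from a point of $\Delta$ stay in $\Delta$ until they reach $[-T,0]\times\{\rho_2\}$. By \eqref{inv} and \eqref{ha}, $Lp$, $LN$, and $\Lb a$ are smooth functions of $(p,N,a)$ for $N>0$. Let $e(\rho)$ be the largest deviation of $(p,N,a)$ from the static values at radius $\rho$ in $\Delta$. As long as $e$ is small,
\[
 e(\rho)\le Ce(\rho_2)+C\int_\rho^{\rho_2}e .
\]
Since $e(\rho_2)\to0$, Gronwall's inequality gives uniform convergence on $\Delta$. From $L\log|\nu|=b$ we then get $|\nu|\ge c$ on $\Delta$ for large $j$, with $c$ independent of $T$. If $c(T-1)>\rho_2$, the ray $v=v_T$ reaches the radius $s$ before $u=-1$. Then $[-1,0]\times[s,\rho_2]\subset\Delta$, which completes the proof.
\end{proof}

\begin{lemma}[The exterior region]\label{lem-exterior}
Suppose that $\cQ=\cW$ and that $m$ is bounded below on some cylinder $\{\rho=\rho_0\}$. Let $\rho_1$ be large and put $\cC=\{\rho=\rho_1\}$. Label the outgoing rays that cross $\cC$ by a coordinate $\tau=\tau(u)$ with $\partial_\tau\rho=-1$ on $\cC$.
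\begin{enumerate}[(i)]
\item For $\rho\ge\rho_1$ one has $|m|+\rho|\psi|+\rho|p|+\rho^2|a|\le C$, with $C$ independent of $\rho_1$. Moreover $\tau\to\infty$ along $\cC$.
\item For any $\tau_j\to\infty$, Lemma~\ref{lem-limit} applies without rescaling, in the coordinate $\tau-\tau_j$. The limit has $F=0$ and $\bar M<1/8$, and $x\to1/\rho$ on the sets given there.
\end{enumerate}
\end{lemma}
\begin{proof}
By monotonicity $m$ is bounded for $\rho\ge\rho_0$. For large $\rho$ we thus have $b=O(1/\rho)$, and $\int q^2d\rho\le C$ on ingoing rays. We integrate from $\Sigma$ along these rays. The Cauchy--Schwarz inequality gives $\psi=O(\rho^{-1/2})$, and then $\Lb h=-b(h-\psi)$ gives $h=O(\rho^{-3/2})$. On outgoing rays $d(\rho\psi)/d\rho=h$, so $\rho\psi$ is bounded. Hence $p=h-\psi=O(1/\rho)$, and \eqref{ha} gives $a=O(\rho^{-2})$.

Since $\int|b|\,d\rho/\rho$ is small for $\rho\ge\rho_1$, both $\lambda$ and $|\partial_\tau\rho|$ are close to $1$ there. Along $\cC$ we have $d\tau=\lambda\,dv$, so $\tau\to\infty$. This proves (i) and \eqref{quiet-hyp}.

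The limit satisfies $\bar M\le M<1/8$. The convergence of $p$ and the bound on $\psi$ imply the convergence of $\psi$, $x$, and $Y$. Suppose that $F\ne0$. For small $\rho$ we have $\bar N>1$, and so $\bar Y\le Y_+(\bar x)$ by Proposition~\ref{prop-well}(i). By \eqref{xY}, $\bar Y$ stays bounded as $\rho\to0$ only if $p_0=2$. Then $c=1$ and $\bar M>0$ in \eqref{JNW}. The limit is therefore the static bubble with $\rho$ multiplied by $8\bar M$ and $\psi$ unchanged. Consequently, as $\rho\to0$,
\[
 \bar x\to0,\qquad \bar Y\to\frac1{8\bar M}>1=Y_+(0).
\]
This contradiction shows that $F=0$, and hence $\bar x=1/\rho$.
\end{proof}

\section{Collapse and Expansion of Bubbles}
By the five-dimensional Raychaudhuri equation, $A^{1/3}$ is a concave function of the $g$-affine parameter along radial null geodesics away from $\Gamma$. We use this in both theorems.

\subsection{Proof of Theorem~\ref{thm-expand}}
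\begin{proof}
Proposition~\ref{prop-well}(ii) gives $\cR=\cQ$. Suppose that $v_*<\infty$. On the ingoing rays with $v$ near $v_*$, the function $Y-Y_-(x)$ is at least its value on $\Sigma$. Hence $Y\ge\sqrt3\,x+c$ for some $c>0$. Since $x<x_c$, this implies $b\le\frac13-c'$ with $c'>0$. That contradicts \eqref{blue} as $v\uparrow v_*$. Thus $\cQ=\cW$.

From $m\le M$ and $N>3/4$ we get $\Lb\log\lambda=b\le C/\rho$. Integrating from $\Sigma$ shows that $\lambda$ has a positive lower bound on each outgoing ray for large $v$. So $A\to\infty$ along the ray, and concavity forces its affine length to be infinite. Ingoing geodesics pass through $\Gamma$ and continue as outgoing ones. This proves (i).

If $m$ were bounded below on $\{\rho=\rho_0\}$, Lemma~\ref{lem-exterior}(ii) would give points with $\rho=1$ and $x\to1>x_c$, which is impossible. Hence $m\to-\infty$ along a sequence of points of this cylinder. There $N\to\infty$, while $4x^2N=Y^2\le16/9$. Thus $x\to0$, that is, $R\to0$ and $r\to\infty$.
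\end{proof}

\subsection{Proof of Theorem~\ref{thm-collapse}(i)}
\begin{proof}
It suffices to prove that $v_*<\infty$. Indeed, the ingoing geodesic $v=v_*$ then never meets $\Gamma$. Along it $A^{1/3}$ is positive, concave, and strictly decreasing, so its affine length is finite.

Suppose therefore that $\cQ=\cW$. Proposition~\ref{prop-well}(iii) gives $m>0$ for $\rho\ge1$, so Lemma~\ref{lem-exterior} applies. Fix a small universal $\varepsilon>0$, and take $\rho_1\ge2$ so large that
\begin{equation}\label{far}
 |b|+p^2<\varepsilon^2,\qquad |a|\le\varepsilon^3\qquad\text{for }\rho\ge\rho_1/2 .
\end{equation}

\smallskip\noindent\emph{Step 1: the mass tends to zero along $\cC$.}
Otherwise Lemma~\ref{lem-exterior}(ii), with $T_j=\tau_j/2$, gives a Schwarzschild limit with $0<\bar M<1/8$. The convergence holds on unit $\tau$-intervals $I_j$ that tend to infinity. Choose $s\in(2\bar M,1/2)$ with $1-2\bar M/s<N_0$. For large $j$, every point of $I_j\times\{s\}$ has $N<N_0$ and $x>1$. By Lemma~\ref{lem-hover}, none of the past outgoing rays from these points is long.

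All these rays therefore start on the compact part of $\Sigma$ where $s/2\le\rho\le s$. In the original coordinate $u$, the lengths of the intervals $I_j$ then tend to zero. Since $|\partial_\tau\rho|\ge c$ on $I_j\times\{s\}$, there are points $B_j$ of these sets with $|\nu(B_j)|\to\infty$. By \eqref{wave}, the affine length $\int\Omega^2dv$ from $\Sigma$ to $B_j$ tends to infinity. The affine derivative $\lambda/\Omega^2$ of $\rho$ is bounded below at the starting points. So the rays are long for large $j$, a contradiction.

\smallskip\noindent\emph{Step 2: choice of a scale.}
Every outgoing ray from $\Gamma$ crosses $\cC$. Suppose that one does not, and let $P$ run along it with $v\to\infty$. The curves $\gamma_P$ share an initial segment on which $x<x_c$. So the point given by Proposition~\ref{prop-well}(iii) has $\rho\ge c$, and $m\ge c/8$ on $\gamma_P\cap\cC$. This contradicts Step~1.

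Hence the rays with $\tau\ge\tau_0$ start on $\Gamma$, for some $\tau_0$. Divide $\rho$, $m$, and $\tau$ by $\rho_1$, so that $\cC=\{\rho=1\}$. Let $\ell(\tau)$ be the largest radius on the ray $\tau$ at which $|b|+p^2\ge\varepsilon^2$. By Proposition~\ref{prop-well}(iii), the ray contains a point with $b\ge1/3$. Thus $0<\ell\le1/2$, and $m>0$ for $\rho\ge\ell(\tau)$.

The function $\ell$ is upper semicontinuous. Let $\tau_j$ maximize $\sqrt{\ell(\tau)}+\tau/8$ on $[\tau_0,j]$, and put $\ell_j=\ell(\tau_j)$. Then $\tau_j\ge j-8$ and
\[
 \ell(\tau)\le\ell^*(\tau):=\Bigl(\sqrt{\ell_j}+\frac{\tau_j-\tau}8\Bigr)^2,\qquad \tau_0\le\tau\le\tau_j .
\]
In particular $|b|+p^2\le\varepsilon^2$ on the compact region
\[
 \cN_j=\{\tau\le\tau_j,\ \ell^*(\tau)\le\rho\le1\}.
\]

\smallskip\noindent\emph{Step 3: estimates on $\cN_j$.}
We claim that
\begin{equation}\label{boot}
 |a|\le\varepsilon^2\bigl((\ell^*/\rho)^2+\sqrt\rho\bigr).
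\end{equation}
At the earliest $\tau$ the region consists of one point of $\cC$, where the inequality is strict by \eqref{far}. Assume \eqref{boot} up to some value of $\tau$. Integrating the equations for $\rho p$ and $m$ outward from $\rho=\ell^*$ gives
\begin{equation}\label{neck}
 |p|\le C\varepsilon\bigl(\ell^*/\rho+\sqrt\rho\bigr),\qquad
 |b|\le C\varepsilon^2\bigl(\ell^*/\rho+\rho\bigr),
\end{equation}
with universal constants. Thus $\int|b|\,d\rho/\rho\le C\varepsilon^2$ on outgoing rays, and $\frac12\le|\partial_\tau\rho|\le2$.

Since $|d\ell^*/d\tau|\le1/4$, the past ingoing ray from $(\tau,\rho)$ stays in $\cN_j$ until it meets $\cC$. At its point $(\tau',\rho')$ we have $\sqrt{\ell^*(\tau')}\le\sqrt{\ell^*(\tau)}+\rho'/4$. Integrate the last equation of \eqref{ha} along this ray, using \eqref{far}, \eqref{neck}, and $1-2b\ge1/2$. The result is
\[
 |a(\tau,\rho)|\le\varepsilon^3\sqrt\rho+C\varepsilon^3\int_\rho^1\Bigl(\frac\rho{\rho'}\Bigr)^{1/2}
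 \Bigl(\frac{\ell^*(\tau)^2}{\rho'^2}+\rho'\Bigr)\frac{d\rho'}{\rho'}
 \le C\varepsilon^3\Bigl(\frac{\ell^*(\tau)^2}{\rho^2}+\sqrt\rho\Bigr).
\]
For small $\varepsilon$ this improves \eqref{boot}. Hence \eqref{boot} and \eqref{neck} hold on all of $\cN_j$. Integrating $p$ from $\cC$ also shows that $\psi$ is bounded on $\cN_j$, uniformly in $j$.

\smallskip\noindent\emph{Step 4: the rescaled limit.}
At $(\tau_j,\ell_j)$ we have $b>0$ and $b+p^2=\varepsilon^2$. If $b<\varepsilon^2/2$ there, then \eqref{boot} gives $|p|\ge\varepsilon/8$ on the ray $\tau_j$ for $\ell_j\le\rho\le2\ell_j$. In either case
\[
 m(\tau_j,2\ell_j)\ge c\,\varepsilon^2\ell_j .
\]
Step~1 now shows that $\ell_j\to0$. Divide $\rho$, $m$, and $\tau-\tau_j$ by $\ell_j$. By Step~3, the rescaled solutions satisfy \eqref{quiet-hyp} with $\rho_0=2$. Lemma~\ref{lem-limit}, with $T_j=\ell_j^{-1/2}$, gives a static limit with $\bar M>0$.

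On the sets in that lemma $\psi$ is bounded and the original radius tends to zero, so $x\to\infty$. If $F\ne0$, then $\bar N>1$ somewhere, which contradicts Proposition~\ref{prop-well}(i). If $F=0$, then $\bar N<N_0$ somewhere. This contradicts Lemma~\ref{lem-hover}, because the outgoing rays start on $\Gamma$. Therefore $v_*<\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-collapse}(ii)}
\begin{proof}
Suppose that there is no trapped orbit. Take $v_0<v_*$ close to $v_*$. Let $P=(u_P,v_0)$ be the point given by Corollary~\ref{cor-blue}, and let $\rho_P$ be its radius. By \eqref{blue},
\[
 \Lambda:=\frac{\lambda(-v_0,v_0)}{\lambda(P)}\ge c\,\rho_P^{-1/3}\longrightarrow\infty\qquad(v_0\uparrow v_*).
\]
Fix a nonzero $\chi\in C_c^\infty((0,1))$, and set
\[
 w=\rho_P\Lambda^{-1/2},\qquad f(v)=\Lambda^{-1/5}\chi\Bigl(\frac{v-v_0}w\Bigr).
\]
Since $w\ge c\Lambda^{-7/2}$, we have $\|f\|_{C^{1/20}}+\|f'\|_{L^1}\to0$. We assume that the data perturbed by $f$ develop no trapped orbit, and derive a contradiction for large $\Lambda$. Constants are independent of $v_0$.

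The perturbed solution agrees with the original one for $v\le v_0$. By Lemma~\ref{lem-ext}, it exists for $v_0\le v\le v_0+w$ and $-v\le u\le u_P$. On the small triangle $u\le-v_0$, all quantities in \eqref{scalar} and \eqref{kappa} are bounded. Hence
\[
 \theta(-v_0,v)=\theta(-v_0,v_0)+f(v)+O(w),\qquad \kappa(-v_0,v)=\kappa(-v_0,v_0)+O(w).
\]
We now work in the strip $-v_0\le u\le u_P$, where $0<N\le1$ and $\lambda\le\kappa\le C$. A subscript $0$ denotes the value on $v=v_0$ at the same $u$. Put
\[
 \delta=w/\rho_0\le\Lambda^{-1/2},\qquad d\mu=|\nu_0|\rho_0^{-1}du .
\]
Since $N(P)=1$, the value $\kappa(P)$ is comparable to $1/\Lambda$. The first equation of \eqref{kappa} and the bound $\rho_P\ge c\Lambda^{-3}$ give
\begin{equation}\label{mu}
 \int(1+q_0^2)\,d\mu\le C\log\Lambda .
\end{equation}

Integrating in $v$ gives $\rho=\rho_0(1+O(\delta))$ and $\nu=\nu_0(1+O(\delta))$. As $N>0$, the last equation of \eqref{kappa} gives
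\begin{equation}\label{flux}
 \int_{v_0}^{v_0+w}\frac{\theta^2}\kappa\,dv\le C\rho_0 .
\end{equation}
Thus $\int|\theta|\,dv\le C\rho_0\sqrt\delta$, and \eqref{scalar} yields $\zeta=\nu_0(q_0+O(\Lambda^{-1/4}))$. We insert this into the equations for $\partial_u\log\kappa$ and $\partial_u\theta$. With \eqref{mu}, we obtain
\[
 \kappa=\kappa_0\bigl(1+O(\Lambda^{-1/4}\log\Lambda)\bigr),\qquad |\theta|\le C\log\Lambda .
\]
The last equation of \eqref{kappa} now gives $\kappa_0|N-N_{v=v_0}|\le C\delta\log^2\Lambda$. Since $\lambda=N\kappa$, it follows that $|\lambda-\lambda_0|\le C\Lambda^{-1/4}\log\Lambda$. Therefore
\[
 |\partial_u(\theta-\theta_0)|=\Bigl|\frac{\lambda\zeta}\rho-\frac{\lambda_0\zeta_0}{\rho_0}\Bigr|
 \le C\Lambda^{-1/4}\log\Lambda\,(1+|q_0|)\frac{|\nu_0|}{\rho_0}.
\]
Using \eqref{mu} once more, we find that the pulse arrives almost unchanged:
\[
 \theta(u_P,v)=\theta(P)+f(v)+O(\Lambda^{-1/4}\log^2\Lambda).
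\]
As $\chi$ is not constant, $\int\theta^2(u_P,v)\,dv\ge c\,w\Lambda^{-2/5}$ for large $\Lambda$. On the other hand, \eqref{flux} bounds this integral by $C\rho_P/\Lambda=Cw\Lambda^{-1/2}$. This is the required contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-BH}}
\begin{proof}
For \eqref{BHdata}, the function $A=r^2\sqrt U$ is strictly increasing. Time symmetry then gives $\lambda=-\nu>0$ and $p=q$. The function $\psi$ is analytic in $1/\rho$ and vanishes at infinity, so $h=O(\rho^{-2})$. Along $\Sigma$ we have $2\rho\,d/d\rho=L+\Lb$, and hence $a=2\rho\,dh/d\rho+bp=O(\rho^{-2})$. Finally,
\[
 \sqrt N=\frac1{2r}\frac{dA}{dr}=1-\frac{r_+-r_+^2}{2r}+O(r^{-2}).
\]
Thus the data are admissible, with the mass \eqref{BHmass}.

The maximum of $x=\sqrt U/r$ is continuous in $r_+$. By Proposition~\ref{prop-well}, it differs from $x_c$ whenever $r_+\ne1/2$. It equals $1/2<x_c$ for $r_+=1$. As $r_+\to0$, the value of $x$ at $r=1$ tends to $1>x_c$. This identifies the two intervals. The remaining statements follow by letting $r_+\to1/2$ and using Theorem~\ref{thm-collapse}(ii).
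\end{proof}

\section{Proof of Lemma~\ref{lem-end}}
\begin{proof}
All points of $\cW$ with $v<v_*$ lie in $\cQ$, and $\rho$ increases with $v$. Lemma~\ref{lem-ext} therefore shows that all points with $u<v_*$ lie in $\cQ$. Since $\partial_vA$ decreases in $u$, we have $A(u,v_*)\le C(v_*-u)\to0$.

Suppose that $m\ge0$ on the ray $v=v_*$ and that $m$ vanishes at one of its points. From that point on, $m=0$ and $q=0$. Then $x\to\infty$, contrary to Proposition~\ref{prop-well}(i). It remains to exclude $m(u_0,v_*)<0$ for some $u_0\in(0,v_*)$. In that case choose $v_1>v_*$ with $m(u_0,v_1)<0$, and put
\[
 D=\{u_0\le u<v_*,\ u\le v\le v_1\}.
\]
We show that the solution extends smoothly to $(v_*,v_*)$.

\medskip\noindent\emph{Rough bounds.}
On $D$ we have $m\le-c$, so $1/N\le C\rho$. Now
\[
 \Lb\log\partial_vA=L\log|\partial_uA|=1/N,
\]
and $\partial_uA=-\partial_vA$ on $\Gamma$. Hence $\partial_vA$ and $\beta:=-\partial_uA$ lie between positive constants. Proposition~\ref{prop-well}(i) gives $Y\le4/3$. Integrating the equation for $\Lb\log Y^2$ from $u=u_0$, we get $Y\ge c$ and $\int(q-2)^2d\rho/\rho\le C$ on each ingoing ray.

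Let $\phi=\log r$. Since $\Lb\phi=1-q/2$, the Cauchy--Schwarz inequality gives $|\phi|\le C+C|\log\rho|^{1/2}$. Consequently
\begin{equation}\label{N3}
 \frac1N=\frac{4A^2e^{-6\phi}}{Y^2}\le C\rho^3 .
\end{equation}

\medskip\noindent\emph{A maximum principle.}
Let $Z$ be smooth on $D$, up to $\Gamma$, and put $K(u)=\max_v|Z(u,v)|$. Suppose that
\begin{equation}\label{mp}
 \Bigl|\partial_uZ+\frac\beta{2A}(Z-\widetilde Z)\Bigr|\le C(1+K),\qquad |\widetilde Z|\le K .
\end{equation}
We claim that $Z$ is bounded. Let $G'=C(1+G)$ with $G(u_0)>K(u_0)$, and suppose that there is a first $u$ at which $K=G$. Up to that time, \eqref{mp} shows that $(G\pm Z)/\rho$ is nondecreasing in $u$. So $G\pm Z\ge c\rho$ along each ingoing ray. The equality $|Z|=G$ can therefore occur only on $\Gamma$. But then one of the smooth functions $G\pm Z$ is $O(A)=O(\rho^2)$ along the ray ending there. This contradiction proves the claim.

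\medskip\noindent\emph{Bounds of all orders.}
Reparametrize $u$ so that $\beta=1$ on $\Gamma$; its range stays finite. A prime denotes $\partial_A$ at fixed $u$, while $\partial_u$ is still taken at fixed $v$. Following the formulation in \cite{Ch86}, set
\[
 H=\phi+2A\phi'=\phi+1-\frac p2 .
\]
Suppressing $u$, we have
\[
 \phi(A)=\int_0^1H(\sigma^2A)\,d\sigma,\qquad
 \mathcal TH:=\frac{H-\phi}A=\int_0^1\sigma^{1/2}H'(\sigma A)\,d\sigma .
\]
Put $\omega=1/(2AN)=2Ae^{-6\phi}Y^{-2}$. Equations \eqref{inv} and \eqref{xY} become
\begin{gather}
 \partial_uH=-\tfrac12\beta\,\mathcal TH-\beta\omega(1+\phi-H),\label{H}\\
 (\log\beta)'=\omega,\qquad(\log Y^2)'=\omega-\tfrac32(H-\phi)\,\mathcal TH,\label{betaY}
\end{gather}
with $\beta=Y=1$ at $A=0$. By \eqref{N3}, $\omega$ is bounded. Thus $Z=H$ satisfies \eqref{mp} with $\widetilde Z=\phi$, and so $H$ and $\phi$ are bounded.

Let $k\ge1$, and assume that $H,\dots,H^{(k-1)}$ are bounded. Put $K(u)=\max_v|H^{(k)}|$. By \eqref{betaY}, the derivatives of $\phi$, $Y$, and $\beta$ of order less than $k$ are bounded, and those of order $k$ are $O(1+K)$. The function $\beta^{(k)}$ is even bounded. Also $(\mathcal TH)^{(i)}=O(1+K)$ for $i<k$. An integration by parts gives
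\[
 (\mathcal TH)^{(k)}=\frac1A\Bigl(H^{(k)}(A)-\bigl(k+\tfrac12\bigr)\int_0^1\sigma^{k-1/2}H^{(k)}(\sigma A)\,d\sigma\Bigr).
\]
The subtracted term is an average of $H^{(k)}$. Differentiate \eqref{H} $k$ times, using $\partial_u|_v=\partial_u|_A-\beta\,\partial_A$. The result is \eqref{mp} for $Z=H^{(k)}$. By induction, all $A$-derivatives of $H$ are bounded. Equations \eqref{H} and \eqref{betaY} then bound all derivatives of $H,\phi,\beta,Y$ in $(u,A)$.

\medskip\noindent\emph{Continuation.}
The function $A(u,v)$ solves $\partial_uA=-\beta(u,A)$ with smooth data on the initial outgoing ray of $D$. So all its derivatives are bounded. The curve $\Gamma$ is its zero set, and $\partial_vA$ and $\beta$ are bounded below. Hence the change back to the original coordinate, in which $\Gamma=\{u=v\}$, is smooth up to the endpoint. It follows that $r$, $R$, and
\[
 e^{2\gamma}:=\frac{\Omega^2}R=-\frac{4\,\partial_uA\,\partial_vA}{r^4Y^2}
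\]
extend smoothly to $\overline D$, with $r$ and $e^{2\gamma}$ positive.

Put $t=(u+v)/2$ and $y=(v-u)/2$. Smoothness of $g$ on $\Gamma$ means that $r$ and $\gamma$ are even in $y$, $R$ is odd, and $\partial_yR=e^\gamma$ at $y=0$. These conditions on the Taylor coefficients, and their $t$-derivatives, pass to the limit $t\uparrow v_*$. The slice $t=v_*$ therefore carries smooth vacuum data near $y=0$. Local existence extends the development past $(v_*,v_*)$, which contradicts the definition of $v_*$.
\end{proof}

\end{document}
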